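\documentclass[11pt]{article}
\usepackage{mathptmx,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{sch}[thm]{Scholium}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{\textbf{Small witnesses for the theorems of\\ Herwig--Lascar and Ribes--Zalesskii}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By a theorem of Herwig and Lascar, partial automorphisms of a finite structure that extend inside some structure omitting a finite family $\cF$ already extend inside a finite one. We show that $2^{m^c}$ points suffice, where $m$ is the size of the given structure and $c$ depends only on the arities and on the sizes of the members of $\cF$. One exponential is unavoidable. Earlier constructions were doubly exponential for $K_r$--free graphs and of tower type in general. We also show that a fixed product of finitely generated subgroups of a free group is separated from any word of length $n$ outside it in a quotient of order polynomial in $n$. Both proofs control the size of a finite object by the degree of a polynomial certificate, the second following Bou-Rabee and McReynolds.
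\end{abstract}

\section{Introduction}

A \emph{partial automorphism} of a relational structure $A$ is an isomorphism between two induced substructures of $A$. A \emph{witness} for a set $\Pi$ of partial automorphisms is a structure that contains $A$ as an induced substructure and in which every member of $\Pi$ extends to an automorphism. When $\Pi$ consists of all partial automorphisms, we speak of a witness for $A$. Hrushovski \cite{Hru} proved that every finite graph has a finite witness and raised the problem of estimating its size. For graphs on $m$ vertices, the worst case is now known to be $2^m$ up to a factor polynomial in $m$; see \cite{BCHK}.

Much less is known when the witness must omit given configurations. A structure is \emph{$\cF$--free} if no member of the family $\cF$ admits a homomorphism into it. Herwig \cite{Her} showed that finite $K_r$--free graphs have finite $K_r$--free witnesses. Herwig and Lascar \cite{HL} then proved, for a finite language and a finite family $\cF$ of finite structures, that an $\cF$--free witness for a finite structure can be replaced by a finite one. Their theorem is a strong form of the residual finiteness of free groups. It implies the theorem of Ribes and Zalesskii \cite{RZ} recalled below, and Solecki \cite{Sol} deduced from it that finite metric spaces have finite witnesses (see also \cite{Ver}).

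The witnesses known to us are very large. For $K_r$--free graphs, the construction of Hodkinson and Otto \cite{HO} is doubly exponential in $m$. The constructions of Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il for metric spaces \cite{HKN19} and for general $\cF$ \cite{HKN} repeat an exponential step, and give a tower whose height grows with the size of the forbidden configurations. The known lower bound for $K_r$--free graphs is only exponential, and the gap was left open in \cite{BCHK}. Our first result shows that a single exponential is enough for every $\cF$.

\begin{thm}\label{Main}
Let $k\geq 2$ and $c=2^{5k^2}$. Fix a relational language whose symbols have arity at most $k$, and a family $\cF$ of structures with at most $k$ points each. Let $\Pi$ be a set of partial automorphisms of a structure $A$ with $m\geq 2$ points. If $\Pi$ has an $\cF$--free witness, finite or infinite, then it has an $\cF$--free witness with at most $2^{m^c}$ points.
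\end{thm}

In \cite{HO} and \cite{HKN}, a point of the new witness is a point of the old one decorated with an arbitrary function on a set of bad configurations. This is why each step costs an exponential. We avoid the cost with an idea resembling the one by which Bou-Rabee and McReynolds \cite{BM} bounded the residual finiteness growth of linear groups: express the property to be kept by a nonzero polynomial of controlled degree, and let that degree dictate the size of the finite object. Our decorations are polynomials of bounded degree in the coordinates of a linear action over $\F_2$. A step then raises the number of coordinates to a fixed power, and the exponential is paid only once, when points are counted at the end. The plan of decorating points and removing obstructions in stages is taken from \cite{HO,HKN}, and the parity equations we use are those of Tseitin \cite{Tse}. For the two most studied classes we obtain the following.

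\begin{cor}\label{MainCor}
Let $m\geq 2$.
\begin{itemize}
\item[(i)] For $r\geq 3$, every $K_r$--free graph on $m$ vertices has a $K_r$--free witness with at most $2^{m^c}$ vertices, where $c$ depends only on $r$. Some triangle-free graph on $m$ vertices has no witness with fewer than $2^{m-1}/m$ vertices.
\item[(ii)] Every metric space with $m$ points and nonzero distances in $[1,k]$ embeds isometrically in a metric space with at most $2^{m^c}$ points in which all of its partial isometries extend to isometries. Here $c$ depends only on $k$.
\end{itemize}
\end{cor}

Scholium \ref{Cliques} improves the exponent in (i) to $49r^2$.

Our second result is about free groups themselves. Let $F$ be free on a finite set $X$, and let $P=H_1\cdots H_k$ be a product of finitely generated subgroups. Ribes and Zalesskii \cite{RZ} proved that for each $g\in F\setminus P$ there is a finite quotient of $F$ in which the image of $g$ lies outside the image of $P$. Let $\D_P(g)$ be the least order of such a quotient; this is the depth function of $P$ in the sense of \cite{DFP}.

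\begin{thm}\label{Products}
There are constants $C$ and $d$, depending on $X$ and $H_1,\dots,H_k$, such that $\D_P(g)\leq C\|g\|^d$ for every $g\in F\setminus P$.
\end{thm}

For the trivial subgroup this is due to Bou-Rabee \cite{B10}. For one subgroup it is due to Louder, McReynolds and Patel \cite{LMP}, who make the subgroup Zariski closed in a suitable representation. We know of no earlier polynomial bound for two or more factors. We construct a representation in which $P$ is cut out by the vanishing of certain matrix entries, and then specialize it as in \cite{BM}. The article ends with some remarks on what these methods leave open.

\paragraph{Notation and Conventions.} We put $[k]=\{1,\dots,k\}$ and write $\|g\|$ for word length. A member of $B^T$ is regarded as a map $T\to B$ and is called a \emph{family}. In Sections \ref{Models} and \ref{MainProof}, all vector spaces are over $\F_2$.

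\section{Polynomial models}\label{Models}

The proof of Theorem \ref{Main} rests on the three lemmas of this section. Fix an action of a group $\Gamma$ on a set $M$, a subset $A\subset M$ with $m\geq 2$ points, and an integer $k\geq 2$. The \emph{trace} of $\gamma\in\Gamma$ is the restriction of $\gamma$ to $A\cap\gamma^{-1}A$.

A \emph{model} is a triple $(B,G,\cP)$, where $B$ is a finite set containing $A$, $G$ is a finite group acting on $B$ with $B=GA$, and $\cP$ is a $G$--invariant vector space of functions $B\to\F_2$. We require two conditions.
\begin{itemize}
\item[(M1)] Every trace is the restriction of an element of $G$.
\item[(M2)] $\cP$ contains the constants, separates the points of $B$, and restricts onto the space of all functions on $A$.
\end{itemize}
The \emph{dimension} of the model is $\dim\cP$. A model of dimension $d$ has at most $2^d$ points. Let $\cP^{(e)}$ be the span of the pointwise products of $e$ members of $\cP$. Then $\cP\subset\cP^{(e)}$, and $(B,G,\cP^{(e)})$ is a model of dimension at most $d^e$.

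For a finite set $T$, we view $\cP^{\otimes T}$ as the space of functions on $B^T$ spanned by the products $\prod_{t\in T}p_t(x_t)$ with $p_t\in\cP$. For a vector space $Z$, we view $\cP^{\otimes T}\otimes Z$ as a space of $Z$--valued functions. If $Z$ is a $G$--module, then $G$ acts on this space by $(gv)(x)=g\,v(g^{-1}x)$.

By (M2), there is a set $E$ with $A\subset E\subset B$ such that restriction $\cP\to\F_2^E$ is bijective. This has two consequences, both of which we call \emph{interpolation}. First, every function $E^k\to Z$ extends uniquely to a member of $\cP^{\otimes k}\otimes Z$. Second, suppose that some variables of such a member are fixed and that it vanishes when the others range over $E$. Then it vanishes when they range over $B$.

A model $(B',G',\cP')$ lies \emph{over} $(B,G,\cP)$ if it comes with a homomorphism $G'\to G$ and an equivariant map $\pi\colon B'\to B$ such that $\pi$ is the identity on $A$ and $\cP\circ\pi\subset\cP'$.

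A family $y\in B^T$ is \emph{linked} if every function in $\cP^{\otimes T}$ that vanishes on $(gA)^T$ for all $g\in G$ also vanishes at $y$. The following facts are immediate. The empty family is linked, and so is every family inside a translate of $A$. Subfamilies of linked families are linked. If $y$ is linked in a model over $(B,G,\cP)$, then $\pi\circ y$ is linked in $(B,G,\cP)$.

Our first lemma is the general device for building one model over another. Given $Z=Z_1\oplus\dots\oplus Z_k$ and $I\subset[k]$, we write $z_I$ and $L_I$ for the projections of a vector $z$ and a subspace $L$ to $\bigoplus_{i\in I}Z_i$.

\begin{lemma}\label{Lift}
Let $(B,G,\cP)$ be a model of dimension $d$. Let $Z=Z_1\oplus\dots\oplus Z_k$ be a direct sum of finite dimensional $G$--modules, let $L\leq Z$ be a submodule, and let $u\in\cP^{\otimes k}\otimes Z$. Suppose that
\begin{equation}\label{Hyp}
(u-gu)(x)_I\in L_I
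\end{equation}
whenever $g\in G$ extends a trace with image $D$, $I\subset [k]$, and $x\in B^k$ has $x_i\in D$ for all $i\in I$.

Then there are a model $(B',G',\cP')$ over $(B,G,\cP)$, of dimension at most $d+d^{k-1}\dim Z$, and functions
\[ f_i\in\cP'\otimes\cP^{\otimes([k]\setminus\{i\})}\otimes Z_i\qquad(i\in[k]) \]
with the following property. Write $f_i(y;x)$ for $y\in B'$ and $x\in B^k$, the entry $x_i$ being ignored. If $g'\in G'$ has image $g\in G$, and if $y_i\in g'A$ and $x_i=\pi(y_i)$ for all $i\in I$, then
\begin{equation}\label{Concl}
\big(f_i(y_i;x)\big)_{i\in I}\in (gu)(x)_I+L_I.
\end{equation}
\end{lemma}

\begin{proof}
Put $N_i=\cP^{\otimes([k]\setminus\{i\})}\otimes Z_i$. For $v\in\cP^{\otimes k}\otimes Z$ and $b\in B$, let $v_i^b\in N_i$ be obtained from the $Z_i$--component of $v$ by setting $x_i=b$. Note that $g(v_i^b)=(gv)_i^{gb}$. Let $\Theta=\cP^{\otimes k}\otimes L$. The group $G'=\Theta\rtimes G$ acts on $B\times N_1\times\dots\times N_k$ by
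\[ (\theta,g)\cdot\big(b,(\nu_i)_i\big)=\big(gb,\,(g\nu_i+\theta_i^{gb})_i\big). \]
Identify $a\in A$ with the point $(a,(u_i^a)_i)$. Put $B'=G'A$, and let $\pi$ be the projection to $B$.

Let $\cP'$ be spanned by $\cP\circ\pi$ and the linear functionals of the $\nu_i$. A linear functional of $g\nu_i+\theta_i^{gb}$ is a linear functional of $\nu_i$ plus a function of $b$ that lies in $\cP$. Hence $\cP'$ is $G'$--invariant. Condition (M2) and the dimension bound are clear.

To check (M1), take a trace with image $D$ and an element $g\in G$ extending it. Put $\delta=u-gu$. For $x\in E^k$, let $I=\{i: x_i\in D\}$, and use \eqref{Hyp} to choose $\theta(x)\in L$ with $\theta(x)_I=\delta(x)_I$. By interpolation, this defines $\theta\in\Theta$, and $\theta_i^b=\delta_i^b$ for all $i$ and all $b\in D$. If $a$ is in the domain of the trace and $b=ga$, then
\[ g(u_i^a)+\theta_i^b=(gu)_i^b+\delta_i^b=u_i^b. \]
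So $(\theta,g)$ sends $a$ to $b$ in $B'$, as required.

Finally, let $f_i\big((b,(\nu_j)_j);x\big)=\nu_i(x)$. If $g'=(\theta,g)$, $y_i\in g'A$ and $x_i=\pi(y_i)$, then $f_i(y_i;x)$ is the $Z_i$--component of $(gu)(x)+\theta(x)$. Since $\theta(x)\in L$, this gives \eqref{Concl}.
\end{proof}

We first use Lemma \ref{Lift} to record the $\Gamma$--orbits of tuples. The decoration is modeled on the witnesses for relational structures in \cite{HKN}. For $z\in M^k$, let $[z]$ be its $\Gamma$--orbit, regarded as a basis vector of the free vector space on $\Gamma\backslash M^k$. Let $U$ be the span of the vectors $[a]$ with $a\in A^k$.

\begin{lemma}\label{Types}
There are a model $(B_0,G_0,\cP_0)$ of dimension at most $m^{6k^2}$ and a function $\tau\in\cP_0^{\otimes k}\otimes U$ with the following properties.
\begin{itemize}
\item[(a)] $\tau(ga)=[a]$ for all $g\in G_0$ and $a\in A^k$.
\item[(b)] If $y\in B_0^T$ is linked and $|T|\leq k$, then there is $\psi\in M^T$ such that $\tau(y\circ\alpha)=[\psi\circ\alpha]$ for every map $\alpha\colon[k]\to T$.
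\end{itemize}
\end{lemma}

\begin{proof}
Start with the model $(A,\Sym(A),\F_2^A)$. Let each $Z_i$ be $U$ with the trivial action, let $L$ be the kernel of the sum map $Z\to U$, and let $u(a)=([a],0,\dots,0)$. If $I\neq[k]$, then $L_I$ is the whole of $\bigoplus_{i\in I}Z_i$. If $I=[k]$ and $g$ extends the trace of $\gamma$, then every $x\in D^k$ has $g^{-1}x=\gamma^{-1}x$, so $(u-gu)(x)=0$. Thus \eqref{Hyp} holds.

Lemma \ref{Lift} gives a model $(B_0,G_0,\cP')$ of dimension at most $m+km^{2k-1}\leq m^{3k}$. Put
\[ \tau(y)=\sum_{i=1}^k f_i(y_i;\pi\circ y),\qquad \cP_0=(\cP')^{(2k)}. \]
Then $\tau\in(\cP')^{\otimes k}\otimes U$, and (a) is the case $I=[k]$ of \eqref{Concl}.

For (b), we may assume that $T$ is nonempty. Fix a surjection $\beta\colon[k]\to T$. Let $\Omega$ be the set of $\Gamma$--orbits in $M^T$ that meet $A^T$, and pick a representative $\psi_\omega\in A^T$ of each $\omega\in\Omega$. Let $\chi_\omega(y)$ be the coefficient of $[\psi_\omega\circ\beta]$ in $\tau(y\circ\beta)$. If $y=ga$ with $a\in A^T$, then (a) shows that $\chi_\omega(y)=1$ exactly when $a\in\omega$. Hence the identities
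\[ \sum_{\omega\in\Omega}\chi_\omega(y)=1,\qquad \chi_\omega(y)\big(\tau(y\circ\alpha)-[\psi_\omega\circ\alpha]\big)=0 \]
hold on every $(gA)^T$, for all $\omega$ and $\alpha$. Every term in them is a product of at most $2k$ functions from $\cP'$, so their coordinates lie in $\cP_0^{\otimes T}$. They therefore hold at each linked $y$. The first identity provides $\omega$ with $\chi_\omega(y)=1$, and the second shows that $\psi=\psi_\omega$ works.
\end{proof}

The last lemma removes obstructions. A set $I$ of vertices of a graph $\Lambda$ is a \emph{cut} if $\Lambda-I$ is empty or disconnected. The \emph{graph} of a family $y\in B^S$ has vertex set $S$, and distinct $i,j\in S$ are joined when $(y_i,y_j)$ is linked.

\begin{lemma}\label{Cuts}
Over each model $(B,G,\cP)$ of dimension $d$ there is a model $(B',G',\cP')$ of dimension at most $d^{8^k}$ with the following property. For every $y\in(B')^S$ with $1\leq|S|\leq k$, the graph of $y$ has a cut $I$ such that $(\pi\circ y)|_I$ is linked in $(B,G,\cP)$.
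\end{lemma}

\begin{proof}
Put $\cQ=\cP^{(2^k)}$ and $q=\dim\cQ$. We will apply Lemma \ref{Lift} to $(B,G,\cQ)$, and interpolation refers to this model. For each connected graph $\Lambda$ with nonempty vertex set $S\subset[k]$, we define data $Z,L,u$ as follows.

Let $W$ be the space of all $\phi\in\cQ^{\otimes k}$ that vanish at $x$ whenever the entries of $x$ indexed by some cut of $\Lambda$ lie in one translate of $A$. This space is $G$--invariant. Let $\Phi(x)\in W^*$ be evaluation at $x$. Then $\Phi\in\cQ^{\otimes k}\otimes W^*$, and $g\Phi=\Phi$ for all $g\in G$.

A \emph{flow} assigns an element of $W^*$ to each edge of $\Lambda$. Its \emph{divergence} $\partial_i$ at a vertex $i$ is the sum of its values on the edges at $i$. In characteristic two, the divergences of a flow sum to zero. Conversely, on a connected graph, any prescribed divergences with sum zero are realized by a flow on a spanning tree.

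For $i\in S$, let $Z_i$ be the space of $W^*$--valued functions on the edges at $i$. For $i\notin S$, let $Z_i=0$. We regard a flow as an element of $Z$ by restricting it to the edges at each vertex. Let $L$ be the space of flows with zero divergence everywhere.

Fix $s\in S$. For $x\in E^k$ we define a flow $u(x)$. If $\Phi(x)=0$, put $u(x)=0$. Otherwise, since $S$ is a cut, some $j\in S$ has $x_j\notin A$. In that case let $u(x)$ equal $\Phi(x)$ on the edges of a simple path from $s$ to $j$, and zero elsewhere. Extend $u$ to $B^k$ by interpolation. Write $\epsilon_i=1$ for $i=s$, and $\epsilon_i=0$ otherwise. The following statements hold on $E^k$ by construction, and hence on $B^k$ by interpolation:
\begin{align}
\partial_i u(x)&=\epsilon_i\Phi(x) &&\text{if $i\in S$ and $x_i\in A$,}\label{Div}\\
u(x)&=0 &&\text{if $x_i\in A$ for all $i$ in some cut.}\label{Zero}
\end{align}

We verify \eqref{Hyp}, where we may assume $I\subset S$. For $i\in I$, both $x_i$ and $g^{-1}x_i$ lie in $A$. If $I$ is a cut, then the flow $\delta=(u-gu)(x)$ is zero by \eqref{Zero}. Otherwise $\Lambda-I$ is nonempty and connected. By \eqref{Div} and the equality $g\Phi=\Phi$, the divergence of $\delta$ vanishes on $I$. So some flow supported on $\Lambda-I$ has the same divergences as $\delta$. Subtracting it from $\delta$ gives an element of $L$ that agrees with $\delta$ on all edges meeting $I$. Thus $\delta_I\in L_I$.

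Now apply Lemma \ref{Lift} to the direct sum of these data over all $\Lambda$. There are at most $2^{k^2}$ graphs, and each contributes at most $k^2q^k$ to $\dim Z$. Since $q\leq d^{2^k}$ and $d\geq 2$, the new dimension is at most
\[ q+k^22^{k^2}q^{2k-1}\leq d^{2k^2+(2k-1)2^k}\leq d^{8^k}. \]

Fix $\Lambda$ again, and let $f_i$ denote the corresponding component of the functions from Lemma \ref{Lift}. Suppose that $y\in(B')^S$ is such that $(y_i,y_j)$ is linked for every edge $ij$ of $\Lambda$. Extend $\pi\circ y$ in any way to $x\in B^k$. We claim that
\begin{equation}\label{Vanish}
\Phi(x)=0.
\end{equation}

Let $ij$ be an edge. Keep $x_l$ fixed for $l\neq i,j$, and consider the difference between the values of $f_i(y_i;x)$ and $f_j(y_j;x)$ on $ij$. Regard it as a function of $(y_i,y_j)$, with $x_i=\pi(y_i)$ and $x_j=\pi(y_j)$. This function lies in $(\cP')^{\otimes 2}\otimes W^*$. It vanishes on each $(g'A)^2$ by \eqref{Concl}, because $(gu)(x)+L$ consists of flows. It therefore vanishes at our linked pair. Consequently the $f_i(y_i;x)$ fit together into one flow.

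Each $y_i$ lies in some translate of $A$. By \eqref{Concl} with $I=\{i\}$, and by \eqref{Div}, the divergence of this flow at $i$ is $\epsilon_i\Phi(x)$. Summing over $i$ proves \eqref{Vanish}.

To finish, take $y$ as in the statement, identify $S$ with a subset of $[k]$, and let $\Lambda$ be the graph of $y$. If $\Lambda$ is disconnected, take $I=\emptyset$. Otherwise, extend $\pi\circ y$ to $x\in B^k$, and suppose that $x|_I$ is not linked for any cut $I$. For each cut, choose $\phi_I\in\cP^{\otimes I}$ that vanishes on every $(gA)^I$ and equals $1$ at $x|_I$. There are at most $2^k$ cuts, so $\prod_I\phi_I$ lies in $W$. It equals $1$ at $x$, which contradicts \eqref{Vanish}.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{MainProof}

In outline, the argument runs as follows. We stack $k$ models on top of the one from Lemma \ref{Types}. A set of at most $k$ points in the top model either becomes linked one level down, or splits along a subset that does. In the first case, Lemma \ref{Types} maps it to $M$. In the second, we map the two smaller pieces to $M$ by induction and align the maps with an element of $\Gamma$. Small subsets of the top model therefore map to $M$, and so contain no image of a forbidden structure. We first state this without reference to a language.

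\begin{prop}\label{Action}
Let $\Gamma,M,A,m,k$ be as in Section \ref{Models}, and let $c=2^{5k^2}$. There are a set $B\supset A$ with $|B|\leq 2^{m^c}$ and a finite group $G$ acting on $B$ with the following properties.
\begin{itemize}
\item[(a)] Every trace is the restriction of an element of $G$.
\item[(b)] Every $S\subset B$ with $|S|\leq k$ admits a map $\psi\colon S\to M$ such that, for each $g\in G$, some $\gamma\in\Gamma$ satisfies $\psi(ga)=\gamma a$ for all $a\in A\cap g^{-1}S$.
\end{itemize}
\end{prop}

\begin{proof}
Take the model of Lemma \ref{Types}. For $j=1,\dots,k$, let $(B_j,G_j,\cP_j)$ be obtained by applying Lemma \ref{Cuts} to the previous model. Put $B=B_k$ and $G=G_k$. Then (a) holds, and
\[ \dim\cP_k\leq m^{6k^28^{k^2}}\leq m^c, \]
which bounds $|B|$.

Pull $\tau$ back to each $B_j^k$. Given $y\in B_j^T$ with $|T|\leq k$, call $\psi\in M^T$ \emph{standard} if $\tau(y\circ\alpha)=[\psi\circ\alpha]$ for all $\alpha\colon[k]\to T$. This notion is unchanged when $y$ is projected to a lower model. It is preserved by restriction and by composition with elements of $\Gamma$. Taking $\alpha$ surjective shows that two standard maps for the same family differ by an element of $\Gamma$. By Lemma \ref{Types}, every linked family has a standard map, and $a$ is standard for $ga$ whenever $a\in A^T$.

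We prove the following claim by induction on $j\leq k$: for each $y\in B_j^S$ with $|S|\leq j$, there is a map $\psi\in M^S$ that is standard on every $T\subset S$ for which $y|_T$ is linked.

The claim is trivial for empty $S$, which covers $j=0$. Otherwise, Lemma \ref{Cuts} gives a cut $I$ of the graph of $y$ on which $\pi\circ y\in B_{j-1}^S$ is linked. If $I=S$, any standard map for $\pi\circ y$ will do.

If $I\neq S$, write $S=S_1\cup S_2$, where $S_1$ and $S_2$ are proper subsets, $S_1\cap S_2=I$, and no edge joins $S_1\setminus I$ to $S_2\setminus I$. Apply the inductive hypothesis to the restrictions of $\pi\circ y$ to $S_1$ and $S_2$. This gives maps $\psi_1$ and $\psi_2$, both standard on $I$. After composing $\psi_2$ with an element of $\Gamma$, we may assume that they agree on $I$. Let $\psi$ be their union. If $y|_T$ is linked, then $T$ is a clique in the graph of $y$, so it lies in $S_1$ or in $S_2$. Since $(\pi\circ y)|_T$ is also linked, $\psi$ is standard on $T$. This proves the claim.

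For (b), apply the claim with $j=k$ to the inclusion $S\to B$. For $g\in G$, the set $S\cap gA$ is linked. Both $\psi$ and $g^{-1}$ are standard on it, so they differ there by an element of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $M$ be an $\cF$--free witness for $\Pi$, put $\Gamma=\Aut(M)$, and take $B$ and $G$ from Proposition \ref{Action}. For each relation symbol $R$, let $R^B$ consist of the tuples $ga$ with $g\in G$ and $a\in R^A$. Then $G$ acts by automorphisms. Each member of $\Pi$ is a restriction of a trace, so it extends to an element of $G$.

Let $S\subset B$ have at most $k$ points. The map $\psi$ in (b) is a homomorphism from the induced substructure on $S$ to $M$. Indeed, it sends a tuple $ga$ with $a\in R^A$ to a tuple $\gamma a\in R^M$. A homomorphism from a member of $\cF$ to $B$ would therefore give one to $M$. Hence $B$ is $\cF$--free.

It remains to see that $A$ is an induced substructure of $B$. Let $a\in R^B$ have all its entries in $A$, and let $S$ be the set of those entries. Then $\psi(a)\in R^M$. On the other hand, (b) with $g=1$ gives $\psi(a)=\gamma a$ for some $\gamma\in\Gamma$. So $a\in R^M$, and thus $a\in R^A$.
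\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
For (i), Henson's $K_r$--free graph \cite{Hen} contains every finite $K_r$--free graph as an induced subgraph, and every isomorphism between its finite induced subgraphs extends to an automorphism. Apply the preceding proof with $k=r$. The resulting structure is a graph, because its edges are translates of edges of $A$.

The lower bound is Hrushovski's argument. Take an independent set $Y$ of size $m-1$ and one further vertex joined to $\lfloor(m-1)/2\rfloor$ points of $Y$. In a witness, every permutation of $Y$ extends to an automorphism. So every subset of $Y$ of size $\lfloor(m-1)/2\rfloor$ is the set of neighbors in $Y$ of some vertex. There are at least $2^{m-1}/m$ such subsets.

For (ii), we may take $k\geq 2$ to be an integer. Let $M$ be the Urysohn space \cite{Ury}. It contains $A$, and isometries between its finite subsets extend to global isometries. Apply Proposition \ref{Action} to its isometry group. For $g\in G$ and distinct $a,a'\in A$, join $ga$ to $ga'$ by an edge of length $d(a,a')$. The minimum of $k$ and the path distance is a $G$--invariant metric on $B$, and on $A$ it is at most $d$.

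Suppose that a path from $a$ to $a'$ were shorter than $d(a,a')$. It would have fewer than $k$ edges, hence at most $k$ vertices. The map $\psi$ on these vertices preserves the length of each edge and satisfies $d(\psi(a),\psi(a'))=d(a,a')$. This contradicts the triangle inequality in $M$.
\end{proof}

For cliques, one round suffices, and the exponent is much smaller.

\begin{sch}\label{Cliques}
In Corollary \ref{MainCor}(i), one can take $c=49r^2$.
\end{sch}

\begin{proof}
Let $\Gamma$ be the automorphism group of Henson's graph. Lemma \ref{Types} with $k=2$ gives a model of dimension at most $m^{24}$. Summing the coordinates of $\tau$ over the orbits of edges gives $\eta\in\cP_0^{\otimes 2}$ such that $\eta(ga,ga')=1$ exactly when $a,a'\in A$ are adjacent.

Carry out the construction in Lemma \ref{Cuts} with $k=r$, with $\cQ=\cP_0^{(r-1)}$, and with $\Lambda=K_r$ as the only graph. The new model has dimension at most $q+r^2q^{2r-1}\leq m^{49r^2}$. Make $B'$ a graph whose edges are the translates of the edges of $A$. Then $\eta=1$ on the projection of each edge, so $A$ is an induced subgraph.

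The only cut of $K_r$ is its whole vertex set, and $A$ is $K_r$--free. Hence $\prod_{i<j}\eta(x_i,x_j)$ lies in $W$. This function would equal $1$ on the projection of an $r$--clique of $B'$, contrary to \eqref{Vanish}.
\end{proof}

\section{Proof of Theorem \ref{Products}}

We call the elements of $X\cup X^{-1}$ \emph{letters}, and in this section matrices act on row vectors. Put $R_i=H_1\cdots H_i$, so that $R_1\subset\dots\subset R_k=P$. Fix a finite generating set for each $H_i$. Let $\cS$ be the finite family consisting of the sets $R_i$ and the sets $R_iv$, where $v$ is a prefix of a chosen generator of $H_i$.

\medskip\noindent\textbf{Step 1: one finite quotient.} Call two elements of $F$ equivalent if they belong to the same members of $\cS$. There are finitely many classes, and we choose a representative of each. By the theorem of Ribes and Zalesskii, there is a finite quotient $Q$ of $F$, with quotient map $g\mapsto\overline g$, that separates each representative from each member of $\cS$ not containing it. For $g\in F$, let $z(g)\in Q$ be the image of the representative of $g$. Then
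\begin{equation}\label{Pattern}
z(g)\in\overline R\iff g\in R\qquad(R\in\cS).
\end{equation}

For a letter $x$, call a pair $(z,z')\in Q^2$ \emph{$x$--admissible} if $z\in\overline R$ implies $z'\in\overline{Rx}$ whenever both $R$ and $Rx$ lie in $\cS$. The pairs $(z,z\overline x)$ are $x$--admissible. By \eqref{Pattern}, so are the pairs $(z(g),z(gx))$.

Let $N_x$ be the $Q\times Q$ matrix with entry $2|Q|$ at each pair $(z,z\overline x)$, entry $1$ at the other $x$--admissible pairs, and entry $0$ elsewhere. It is invertible over $\Q$, being diagonally dominant after a permutation of its columns. Let $V_R\subset\Q^Q$ be spanned by the basis vectors indexed by $\overline R$. If $R,Rx\in\cS$, then $V_RN_x\subset V_{Rx}$, and equality holds by comparing dimensions. The same argument applies to $x^{-1}$, so
\begin{equation}\label{Transport}
V_RN_x=V_{Rx}=V_RN_{x^{-1}}^{-1}\qquad(R,Rx\in\cS).
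\end{equation}

\medskip\noindent\textbf{Step 2: a representation.} We use a form of the ping-pong construction. Choose distinct lines $\ell_x\subset\Q^2$, one for each letter, and let $J_x$ be the projection onto $\ell_x$ along $\ell_{x^{-1}}$. Define
\[ \rho(x)=t\,J_x\otimes N_x+t^{-1}J_{x^{-1}}\otimes N_{x^{-1}}^{-1}. \]
Since $J_x$ and $J_{x^{-1}}$ are complementary idempotents, $\rho(x)\rho(x^{-1})=1$. We obtain a representation
\[ \rho\colon F\longrightarrow\GL\big(2|Q|,\Q[t,t^{-1}]\big), \]
whose values we view as $Q\times Q$ arrays of $2\times2$ blocks.

Put $\widehat V_R=\Q(t)^2\otimes V_R$. By \eqref{Transport}, the invertible matrix $\rho(x)$ maps $\widehat V_R$ onto $\widehat V_{Rx}$ whenever $R,Rx\in\cS$. Reading the generators of $H_i$ letter by letter shows that $\rho(H_i)$ preserves $\widehat V_{R_i}$. These subspaces increase with $i$, so $\widehat V_{R_1}\rho(h)\subset\widehat V_P$ for every $h\in P$. In other words,
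\begin{equation}\label{Blocks}
\rho(h)_{z,z'}=0\qquad(h\in P,\ z\in\overline{R_1},\ z'\notin\overline P).
\end{equation}

Now let $g=x_1\cdots x_n$ be a reduced word outside $P$; note that $n\geq1$. By \eqref{Pattern}, we have $z(1)\in\overline{R_1}$ and $z(g)\notin\overline P$. The coefficient of $t^n$ in the block $\rho(g)_{z(1),z(g)}$ is
\[ (N_{x_1}\cdots N_{x_n})_{z(1),z(g)}\cdot J_{x_1}\cdots J_{x_n}. \]
The scalar factor is positive, because the $N_x$ have nonnegative entries and each pair $(z(x_1\cdots x_{i-1}),z(x_1\cdots x_i))$ is $x_i$--admissible. The matrix factor is nonzero, because $J_{x_{i+1}}$ is injective on $\ell_{x_i}$ when $x_{i+1}\neq x_i^{-1}$. So there is a matrix entry that vanishes on $\rho(P)$ and whose value at $\rho(g)$ has a nonzero coefficient of $t^n$.

\medskip\noindent\textbf{Step 3: specialization.} We conclude as in \cite[Lemma 2.2]{BM}, by passing to a small prime field in which this entry survives. Choose a positive integer $\Delta$ that clears the denominators in all the $\rho(x)$. The chosen entry of $(\Delta t)^n\rho(g)$ is a polynomial $f\in\Z[t]$ of degree $2n$. Its leading coefficient $a$ satisfies $|a|\leq C_0^n$, where $C_0$ does not depend on $g$.

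By Chebyshev's estimates, the product of $|a|\Delta$ with all the primes up to $2n+1$ is at most $C_1^n$, and some prime $p\leq C_2n$ does not divide it. Thus $p>2n+1$ and $p\nmid a\Delta$. The reduction of $f$ modulo $p$ is nonzero and has at most $2n$ roots, so $f(t_0)\neq0$ for some $t_0\in\F_p^\times$.

Reducing modulo $p$ and setting $t=t_0$ gives a homomorphism $F\to\GL(2|Q|,\F_p)$. By \eqref{Blocks}, the chosen entry vanishes on the image of $P$, while it is nonzero on the image of $g$. Therefore
\[ \D_P(g)\leq p^{4|Q|^2}\leq(C_2n)^{4|Q|^2}, \]
and $Q$ does not depend on $g$.\qed

\medskip
Step 2 is worth recording on its own.

\begin{sch}
For each product $P$ of finitely many finitely generated subgroups of $F$, there is a representation of $F$ over $\Q[t,t^{-1}]$ in which $P$ is exactly the set of elements on which a fixed set of matrix entries vanishes.
\end{sch}

\section{Final remarks}

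The two theorems measure different things. Theorem \ref{Main} is uniform in the structure, and its symmetries act linearly in a dimension polynomial in $m$, over the fixed field $\F_2$. In Theorem \ref{Products} the subgroups are fixed, the dimension is bounded, and the field grows with the word. The exponent $4|Q|^2$ there comes from the qualitative theorem of Ribes and Zalesskii, and we have made no attempt to estimate it.

Theorem \ref{Main} shows that one exponential is both necessary and sufficient, but it does not determine the exponent $c$. The lower bound in Corollary \ref{MainCor} leaves room for $c=1$ up to a constant factor, and our method, which decorates each point with a polynomial in several other points, does not reach that value.

\begin{ques}
Does every $K_r$--free graph on $m$ vertices have a $K_r$--free witness with at most $C_r^{\,m}$ vertices, for some constant $C_r$?
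\end{ques}

\end{document}
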